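\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newcommand\R{{\mathbb R}}
\newcommand\cU{{\mathcal U}}
\newcommand\cK{{\mathcal K}}
\newcommand\cC{{\mathcal C}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rmq}{Remark}[section]

\begin{document}

\title[Rough solutions to the Einstein equations with boundary]{Strichartz estimates up to a timelike boundary and rough solutions to the initial boundary value problem for the Einstein equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the initial boundary value problem for the vacuum Einstein equations, in harmonic gauge and with constraint preserving Sommerfeld conditions, is locally well-posed for large data in $H^s$, $s>13/6$. This is one third of a derivative below the Lipschitz threshold. The proof relies on a Strichartz estimate for rough metrics which holds up to the boundary and involves no boundary condition.
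\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary and let $\Gamma_T=[0,T]\times\partial\Omega$. We study the vacuum Einstein equations in harmonic gauge on $[0,T]\times\Omega$,
\begin{equation}\label{EE}
\left\{\begin{array}{l}
\Ric(g)=0,\qquad \cC_\beta:=g^{\mu\alpha}\big(\partial_\mu g_{\alpha\beta}-\tfrac12\partial_\beta g_{\mu\alpha}\big)=0,\\[2pt]
(g,\partial_tg)|_{t=0}=(f_0,f_1).
\end{array}\right.
\end{equation}
The unknown is a Lorentzian metric of signature $(-,+,+,+)$. We require it to be \emph{admissible}: the slices $\{t=\mathrm{const}\}$ are spacelike and $\Gamma_T$ is timelike.

If $\Omega=\R^3$, the energy method solves \eqref{EE} for data in $H^s\times H^{s-1}$ with $s>5/2$, the range where the metric is Lipschitz \cite{HKM}. Going lower requires dispersion. Bahouri and Chemin \cite{BC} reached $s>9/4$ and Tataru \cite{Ta2} reached $s>13/6$, by proving Strichartz estimates with a loss for rough metrics. Klainerman and Rodnianski \cite{KR} and Smith and Tataru \cite{ST2} then obtained $s>2$, and the case of $L^2$ curvature was settled, in another gauge, in \cite{KRS}.

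With a timelike boundary, the first well-posed formulation is due to Friedrich and Nagy \cite{FN}. In harmonic gauge, Kreiss and Winicour \cite{KW} found a hierarchy of Sommerfeld conditions which preserves the constraints, and energy estimates for such conditions were established by Kreiss, Reula, Sarbach and Winicour \cite{KRSW}. Other boundary data have been studied since, see \cite{FS,AA} and recently \cite{SVK,Su}. As far as we know, all the available results concern metrics which are at least Lipschitz, and none of them uses dispersion.

There is a reason for this. Near a boundary, whispering gallery modes rule out some of the flat Strichartz estimates even for smooth metrics \cite{Iv}. The estimates which are known on general domains \cite{BLP,BSS} are obtained by reflecting a Dirichlet or Neumann solution across the boundary. The work closest to ours is that of Burq and Schippa \cite{BS}, who combine such a reflection with \cite{Ta2} to solve a two dimensional quasilinear Maxwell system below the Lipschitz threshold. Sommerfeld conditions have no reflection symmetry. Moreover, for \eqref{EE} the normal to the boundary depends on the unknown and is not tangent to the time slices.

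Here we dispense with reflection, and recover Tataru's exponent in the presence of a boundary. We first describe the boundary conditions. On $\Gamma_T$, let $N$ be the outward $g$-unit normal, let $U$ be the future $g$-unit vector which is tangent to $\Gamma_T$ and orthogonal to $\{t\}\times\partial\Omega$, and set $K=U+N$. Let $\gamma_{AB}$ be the metric induced on $\{t\}\times\partial\Omega$, and $k_{AB}$ the restriction of $K^\mu\partial_\mu g_{\alpha\beta}$ to this surface. Following \cite{KW,KRSW}, we impose
\begin{equation}\label{BCE}
K^\mu K^\alpha\partial_\mu g_{\alpha\beta}=G_\beta,\qquad k_{AB}\equiv\widehat G_{AB}\ \text{ modulo multiples of }\gamma_{AB}\qquad\text{on }\Gamma_T .
\end{equation}
The tensor $\widehat G$ is normalized to be trace free for the Euclidean metric of $\partial\Omega$. The four functions $G_\beta$ are gauge data, and $\widehat G$ carries the two polarizations of the incoming radiation. Writing $\partial=(\partial_t,\nabla)$, we look for solutions in
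\[
X^s_T=\big\{u\in C([0,T];H^s(\Omega))\cap C^1([0,T];H^{s-1}(\Omega))\ :\ \partial u\in L^2(0,T;L^\infty(\Omega))\big\}.
\]

\begin{thm}\label{thmE}
Let $\frac{13}6<s<\frac52$. Let $(f_0,f_1)\in H^s\times H^{s-1}(\Omega)$, with $f_0$ admissible on $\overline\Omega$, satisfy the vacuum constraint equations and $\cC|_{t=0}=0$. Let $G,\widehat G\in H^{s-1}(\Gamma_1)$ be such that \eqref{BCE} holds at $t=0$. Then there exist $T>0$ and a unique admissible metric $g\in X^s_T$ which solves \eqref{EE}, \eqref{BCE}.

The time $T$ depends only on $\Omega$, $s$, a bound for the norms of the data, and a compact set of admissible pairs $(x,g)$ containing the graph of $f_0$. The solution depends continuously on the data in $C([0,T];H^s)\cap C^1([0,T];H^{s-1})$. If the data are smooth and compatible to all orders at $\{0\}\times\partial\Omega$, then $g$ is smooth up to time $T$.
\end{thm}

No smallness or convexity is assumed, and $\partial g$ may be unbounded at $t=0$. The last statement is also new for smooth solutions, whose lifespan is now controlled by the $H^s$ norm of the data. We do not reach the range $s>2$ of the Cauchy problem, and we do not claim that $13/6$ is optimal. As in \cite{KW,KRSW}, the data \eqref{BCE} depend on the gauge, and uniqueness is understood in that gauge.

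Theorem \ref{thmE} will follow from a result on systems with values in $\R^m$,
\begin{equation}\label{QL}
\left\{\begin{array}{ll}
g^{\alpha\beta}(x,u)\partial_\alpha\partial_\beta u=Q(x,u,\partial u)&\text{in }(0,T)\times\Omega,\\
B^\alpha(x,u)\partial_\alpha u+b(x,u)=G&\text{on }\Gamma_T,\\
(u,\partial_tu)|_{t=0}=f=(f_0,f_1).
\end{array}\right.
\end{equation}
The coefficients are smooth in $(x,u)\in\cU$, a relatively open subset of $\overline\Omega\times\R^m$ on which $g$ is admissible, and $Q$ is a polynomial of degree at most two in $\partial u$. We call the boundary condition \emph{hierarchical} if
\begin{equation}\label{hier}
B^\alpha=M\big(K^\alpha\,\mathrm{Id}-F^\alpha\big),\qquad K=U+\mu N,\qquad \Pi_iF^\alpha\Pi_j=0\ \text{ for }j\geq i .
\end{equation}
Here $M$ is invertible, $\mu>0$, $U$ is any future unit timelike vector tangent to $\Gamma_T$, and the $\Pi_i$ are the projections associated to a direct sum decomposition of $\R^m$. All of these depend smoothly on $(x,u)$.

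\begin{thm}\label{thmQL}
Assume \eqref{hier}. Let $\frac{13}6<s<\frac52$, $R>0$, and let $\cK_0\subset\cU$ be compact. There exists $T\in(0,1]$ with the following property. If
\[
\|f\|_{H^s\times H^{s-1}}+\|G\|_{H^{s-1}(\Gamma_1)}\leq R,
\]
if the graph of $f_0$ lies in $\cK_0$, and if the boundary condition holds at $t=0$, then \eqref{QL} has a unique solution $u\in X^s_T$ with graph in $\cU$. The map $(f,G)\mapsto(u,\partial_tu)$ is continuous with values in $C([0,T];H^s\times H^{s-1})$. If the data are smooth and compatible to all orders, $u$ is smooth on $[0,T]\times\overline\Omega$.
\end{thm}

The dispersive input is the next estimate. Let $H^{\sigma,q}(\Omega)$ be the space of restrictions to $\Omega$ of the Bessel potential space $H^{\sigma,q}(\R^3)$, and set
\[
\|w\|_{E_T}=\|w\|_{L^\infty L^2}+\|\partial w\|_{L^\infty L^2}+\|\partial w\|_{L^2(\Gamma_T)} .
\]
The last term contains all first order derivatives, including the normal one.

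\begin{thm}\label{thmS}
Let $T\leq1$ and $P=g^{\alpha\beta}(t,x)\partial_\alpha\partial_\beta$. Assume that $g$ takes values in a compact set of Lorentzian matrices with $g^{00}<0$, that $g^{ij}\partial_id\,\partial_jd\geq c>0$ wherever $d=\mathrm{dist}(x,\partial\Omega)\leq c$, and that $\|\partial g\|_{L^2L^\infty}\leq A_0$. Let $2<p<\infty$, $\frac1p+\frac1q=\frac12$ and $\rho>\frac7{3p}$. Then, for all $w\in H^2((0,T)\times\Omega)$,
\begin{equation}\label{Str}
\|\partial w\|_{L^pH^{-\rho,q}(\Omega)}\leq C\big(\|w\|_{E_T}+\|Pw\|_{L^1L^2}\big),
\end{equation}
where $C$ depends only on $\Omega$, $p$, $\rho$, $c$, $A_0$ and the compact set.
\end{thm}

In flat space one may take $\rho=2/p$. The additional $1/(3p)$ is the loss found in \cite{Ta2} without boundary, and it cannot be reduced for general Lipschitz metrics \cite{ST1}. Thus the boundary costs an arbitrarily small number of derivatives once the traces are controlled.

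The mechanism is as follows. At frequency $\lambda$, the argument of \cite{Ta2} splits time into $\lambda^{1/3}$ slabs. We extend $\partial w$ by zero, so that its trace acts as a source, and we choose the slabs so that this source has $L^2$ norm $\lambda^{-1/6}$ on each of them. By duality, it is tested against the trace of a wave of unit energy. On one slab such a trace is at most of size $\lambda^{1/6+\varepsilon}$, essentially the size it has for a gallery mode of width $\lambda^{-2/3}$. The two powers cancel. The idea of treating boundary values as a source appears, for the Schr\"odinger equation outside an obstacle, in \cite{IP}. For the trace bound, see \cite{GS,Ta1,BGT} in the smooth case and \cite{Bl} for spectral clusters of rough metrics. We give a direct proof which allows rough dependence on time.

We write $a\lesssim b$ when $a\leq Cb$ with $C$ depending only on the fixed quantities in the statement under consideration. In particular, $C$ never depends on a frequency or on $T\leq1$. We also write $w[t]=(w(t),\partial_tw(t))$. Dividing by $-g^{00}$, we normalize all wave operators so that $g^{00}=-1$, except in Lemma \ref{lemtrace}.

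\section{The wave flow on a short time slab: traces on a timelike hyperplane}

\subsection{Operators with almost constant coefficients}
For a function $y$ on $\R^{1+3}$, let $\Tr y$ be the $L^2$ norm of its restriction to $\{x_3=0\}$.

\begin{lemma}\label{lemtrace}
Let $0<\theta\leq1\leq\Lambda$. Let $L=g^{\alpha\beta}\partial_\alpha\partial_\beta$ have smooth, real, symmetric coefficients on $\R^{1+3}$. Assume that, for a constant matrix $g_0$ with $|g_0|\lesssim1$,
\[
g^{33}\gtrsim1,\qquad g_0^{33}\gtrsim1,\qquad \|g-g_0\|_{L^\infty}+\|\partial g\|_{L^1L^\infty}\lesssim\theta .
\]
Let $y$ be a real Schwartz function with space-time spectrum in $\{|\xi|\leq\Lambda\}$, such that
\[
\|y\|_{L^\infty L^2}+\theta^{-1/2}\|y\|_{L^2L^2}+\Lambda^{-1}\|Ly\|_{L^1L^2}\lesssim1 .
\]
Then $(\Tr y)^2\lesssim\Lambda\theta^2+\theta^{-1}$.
\end{lemma}

\begin{proof}
After division we may assume $g^{33}=g_0^{33}=1$. Set $V=g^{3\beta}\partial_\beta$ and $V_0=g_0^{3\beta}\partial_\beta$, so that $Vx_3=V_0x_3=1$. Let $\kappa\geq1$ be a large constant and $\sigma_0=\kappa\theta\Lambda$. Until $\kappa$ is fixed, implicit constants do not depend on it.

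We make a Littlewood--Paley decomposition in the single variable $\zeta=g_0^{3\beta}\xi_\beta$,
\[
y=y_{\rm low}+\sum_\sigma y_\sigma .
\]
Here $|\zeta|\lesssim\sigma_0$ on the spectrum of $y_{\rm low}$, $|\zeta|\sim\sigma$ on that of $y_\sigma$, and $\sigma$ runs over dyadic values with $\sigma_0\leq\sigma\lesssim\Lambda$. A multiplier at scale $\sigma$ in $\zeta$ has the form
\[
y\mapsto\int\sigma k(\sigma r)\,y(\cdot-rV_0)\,dr,\qquad k\in\mathcal S(\R),
\]
and translation by $rV_0$ shifts $x_3$ by $r$. Hence
\begin{equation}\label{reprod}
(\Tr y_{\rm low})^2\lesssim\sigma_0\|y\|_{L^2L^2}^2\lesssim\kappa\Lambda\theta^2,\qquad
(\Tr y_\sigma)^2\lesssim\int\frac{\sigma\,y_\sigma^2}{1+\sigma^2x_3^2}\,dtdx .
\end{equation}
We have $\|g-g(\cdot-rV_0)\|_{L^1L^\infty}\lesssim|r|\theta$ and $\|\partial^2y\|_{L^\infty L^2}\lesssim\Lambda^2$. The commutator of $L$ with the multiplier therefore contributes $O(\sigma^{-1}\theta\Lambda^2)$ in $L^1L^2$. Since $\theta\Lambda\leq\sigma$, we get
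\begin{equation}\label{ysig}
\|Ly_\sigma\|_{L^1L^2}+\|\partial y_\sigma\|_{L^\infty L^2}\lesssim\Lambda,\qquad \|y_\sigma\|_{L^\infty L^2}\lesssim 1,\qquad\|Vy_\sigma\|_{L^\infty L^2}\lesssim\sigma .
\end{equation}

Let $f(x_3)=\arctan(\sigma x_3/\kappa)$ and $I=\int f'y_\sigma^2$. Then $|f''|\leq\kappa^{-1}\sigma f'$ and $f'(x_3+r)\lesssim(1+\sigma|r|)^2f'(x_3)$. By the second property, Bernstein's inequalities hold with the weight $f'$:
\begin{equation}\label{wB}
\sigma^2I\lesssim\int f'|V_0y_\sigma|^2,\qquad\int f'|\partial y_\sigma|^2\lesssim\Lambda^2I .
\end{equation}
Set $\mathcal Q=g^{\alpha\beta}\partial_\alpha y_\sigma\partial_\beta y_\sigma$. Integration by parts gives the two identities
\begin{align*}
\int Ly_\sigma\,fVy_\sigma&=-\int f'|Vy_\sigma|^2+\frac12\int f'\mathcal Q+O(\theta\Lambda^2),\\
\int Ly_\sigma\,f'y_\sigma&=-\int f'\mathcal Q-\int f''y_\sigma Vy_\sigma+O(\theta\Lambda^2).
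\end{align*}
The errors come from derivatives of $g$, and are bounded by $\int|\partial g|\,|\partial y_\sigma|(|\partial y_\sigma|+\sigma|y_\sigma|)$. We add half of the second identity to the first, so that $\mathcal Q$ disappears. By \eqref{ysig} and the Cauchy--Schwarz inequality,
\[
\int f'|Vy_\sigma|^2\lesssim\Lambda\sigma+\kappa^{-2}\sigma^2I .
\]
As $|(V-V_0)y_\sigma|\lesssim\theta|\partial y_\sigma|$ and $\theta\Lambda\leq\sigma/\kappa$, \eqref{wB} now yields $\sigma^2I\lesssim\Lambda\sigma+\kappa^{-2}\sigma^2I$. We fix $\kappa$ so large that the last term is absorbed, and obtain $I\lesssim\Lambda/\sigma$. By \eqref{reprod}, $\Tr y_\sigma\lesssim(\Lambda/\sigma)^{1/2}$. The sum over $\sigma\geq\sigma_0$ is $O(\theta^{-1/2})$.
\end{proof}

\subsection{Free waves for the regularized metric}\label{secfree}
In the rest of this section $g$ is defined on $[0,T]\times\R^3$ and takes values in a compact set of Lorentzian matrices with $g^{00}=-1$ and $g^{33}>0$. We assume that $A(t)=\|\partial g(t)\|_{L^\infty}$ satisfies $\|A\|_{L^2}\lesssim1$, and we fix $(p,q)$ as in Theorem \ref{thmS}. For a large dyadic $\lambda$ we set
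\[
\theta=\lambda^{-1/3},\qquad\delta=\lambda^{-2/3}.
\]
Let $g_\lambda$ be the convolution of $g$ with $\delta^{-4}\varphi_0(t/\delta)\varphi_1(x/\delta)$. Here $\varphi_0$ and $\varphi_1$ are real with integral one, $\varphi_0\in C_0^\infty(-1,1)$ and $\widehat\varphi_1\in C^\infty_0$. For $t\in[\delta,T-\delta]$, let $A_\lambda(t)=\delta^{-1}\int_{t-\delta}^{t+\delta}A$. Then
\begin{equation}\label{glam}
|g-g_\lambda|\lesssim\delta A_\lambda\lesssim\theta,\qquad|\partial^kg_\lambda|\lesssim\delta^{1-k}A_\lambda\quad(k\geq1).
\end{equation}
In particular $P_\lambda=g_\lambda^{\alpha\beta}\partial_\alpha\partial_\beta$ is uniformly hyperbolic, and $g_\lambda^{33}\gtrsim1$. We call \emph{slab} an interval $J\subset[\delta,T-\delta]$ such that
\begin{equation}\label{slab}
|J|+\int_JA_\lambda\leq\theta .
\end{equation}
We use the following theorem of Tataru.

\begin{lemma}[{see \cite[Theorem 1.1]{Ta2}}]\label{lemT}
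Let $\tilde P$ be a uniformly hyperbolic operator on $J\times\R^3$ whose metric $\tilde g$ satisfies $|J|\,\|\partial^2\tilde g\|_{L^1L^\infty}\lesssim1$. Then
\[
\||\nabla|^{1-2/p}v\|_{L^pL^q}\lesssim\|\partial v\|_{L^\infty L^2}+\|\tilde Pv\|_{L^1L^2}.
\]
\end{lemma}

By \eqref{glam} and \eqref{slab}, this applies to $P_\lambda$ on a slab. There $\|\partial g_\lambda\|_{L^1L^\infty}\lesssim\theta$, so it does not matter whether the operator is in divergence form. Below, $S$ and $S'$ denote smooth, real, even multipliers in $x$, supported where $|\xi|\sim\lambda$.

\begin{prop}\label{propfree}
Let $J$ be a slab and let $P_\lambda y=0$ on $J\times\R^3$, with $\|\partial y\|_{L^\infty L^2}\leq1$. Then, for every $\varepsilon>0$,
\[
\|S\partial y\|_{L^p(J;L^q)}\lesssim\lambda^{2/p},\qquad\|S\partial y\|_{L^2(J\times\{x_3=0\})}\lesssim\lambda^{1/6+\varepsilon}.
\]
\end{prop}

\begin{proof}
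The vector $Y=\partial y$ solves a system $\partial_tY=\mathcal B^i\partial_iY$, whose coefficients have spatial frequencies $O(\lambda^{2/3})$ and satisfy $|\partial^k\mathcal B|\lesssim\lambda^k$. Let $v=SY$. Using the system to replace time derivatives by spatial ones, we get
\begin{equation}\label{vb}
\|\partial^kv(t)\|_{L^2}\lesssim_k\lambda^k\|Y(t)\|_{L^2},\qquad\|P_\lambda v(t)\|_{L^2}\lesssim\lambda A_\lambda(t)\|Y(t)\|_{L^2}.
\end{equation}
For the second bound, write $P_\lambda v=SP_\lambda Y+[P_\lambda,S]Y$. As $g_\lambda^{00}$ is constant, $P_\lambda Y$ is a sum of terms $\partial g_\lambda\,\nabla Y$, and $[P_\lambda,S]Y$ is a sum of terms $[g_\lambda,S]\nabla\partial Y$. Only frequencies $\sim\lambda$ of $Y$ contribute, and $[g_\lambda,S]=O(\lambda^{-1}A_\lambda)$ on $L^2$. The first estimate of the proposition now follows from Lemma \ref{lemT}.

By Bernstein's inequality in $x_3$, a time interval of length $O(\delta)$ contributes $O((\lambda\delta)^{1/2})=O(\lambda^{1/6})$ to the second norm. We may therefore assume $\ell=|J|\geq8\delta$, and discard an interval of length $3\delta$ at each end of $J$. Let $\chi,\tilde\chi\in C_0^\infty(J)$ vary at scale $\delta$ on these two intervals and equal one between them, with $\tilde\chi=1$ on the support of $\chi$.

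Tile $\{x_3=0\}$ by squares of side $\ell$ and centers $x_n$. Let $\phi_n,\tilde\phi_n$ be cut-offs at scale $\ell$ around $x_n$, with $\phi_n=1$ on the square and $\tilde\phi_n=1$ on the support of $\phi_n$. Set
\[
\omega_n=(1+|x-x_n|/\ell)^{-2},\qquad e_n=\sup_{t\in J}\|\omega_nY(t)\|_{L^2}.
\]
Since $|\nabla\omega_n|\lesssim\omega_n/|J|$, the energy estimate holds with the weight $\omega_n$. It bounds $e_n$ by the value at one fixed time, so that $\sum e_n^2\lesssim1$. Since $\lambda\ell\geq1$, the bounds \eqref{vb} also hold with this weight on both sides.

Pick $t_0\in J$ with $A_\lambda(t_0)\leq\theta/\ell$, and let $g_{0}=g_\lambda(t_0,x_n)$. Moving first in time and then in space, we see that $|g_\lambda-g_{0}|\lesssim\theta$ on $J\times\operatorname{supp}\tilde\phi_n$. Thus the coefficients $g_{0}+\tilde\chi\tilde\phi_n(g_\lambda-g_{0})$ define an operator $L$ which satisfies the assumptions of Lemma \ref{lemtrace}. The function $v_n=\chi\phi_nv$ satisfies $Lv_n=P_\lambda v_n$ and is supported in a time interval of length at most $\theta$. Moreover
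\[
\|\partial^kv_n\|_{L^\infty L^2}\lesssim_k\lambda^ke_n,\qquad\|Lv_n\|_{L^1L^2}\lesssim\lambda e_n,
\]
because the first and second derivatives of $\chi\phi_n$ are $O(1)$ and $O(\delta^{-1})$ respectively in $L^1L^\infty$.

Let $\Pi$ be a smooth space-time truncation to frequencies $\leq\Lambda=\lambda^{1+\varepsilon}$. We have $\|[L,\Pi]v_n\|_{L^1L^2}\lesssim\Lambda^{-1}\theta\lambda^2e_n$. Hence Lemma \ref{lemtrace} applies to $\Pi v_n/e_n$ and gives $(\Tr\Pi v_n)^2\lesssim\lambda^{1/3+\varepsilon}e_n^2$. Finally, $\Tr(1-\Pi)v_n\lesssim\Lambda^{1-k}\|v_n\|_{H^k}\lesssim e_n$ for large $k$. It remains to sum the squares over $n$.
\end{proof}

\subsection{Construction of test waves}
Let $\Delta_\lambda$ be the Littlewood--Paley projection in $x$. We return to the rough operator $P=g^{\alpha\beta}\partial_\alpha\partial_\beta$.

\begin{prop}\label{proptest}
Let $J$ be a slab and let $h\in C_0^\infty(J\times\R^3)$ with $\|h\|_{L^{p'}L^{q'}}\leq1$. There exists a smooth function $z$ on $J\times\R^3$ such that
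\[
\|\partial z\|_{L^\infty L^2}+\|Pz-\Delta_\lambda h\|_{L^1L^2}\lesssim\lambda^{2/p},\qquad\|\partial z\|_{L^2(J\times\{x_3=0\})}\lesssim\lambda^{2/p+1/6+\varepsilon}.
\]
\end{prop}

\begin{proof}
Let $z_0$ solve $P_\lambda z_0=\Delta_\lambda h$, with zero Cauchy data at the right endpoint of $J$. With $D=\partial_t-g_\lambda^{0i}\partial_i$, consider the coercive bilinear energy
\[
\mathcal E(y,z_0)=\int Dy\,Dz_0+(g_\lambda^{ij}+g_\lambda^{0i}g_\lambda^{0j})\partial_iy\,\partial_jz_0\,dx .
\]
If $P_\lambda y=0$, then
\[
\frac d{dt}\mathcal E(y,z_0)=-\int\Delta_\lambda h\,Dy\,dx+O\big(A_\lambda\|\partial y\|_{L^2}\|\partial z_0\|_{L^2}\big).
\]
In the integral we may replace $\partial y$ by $S'\partial y$ for a suitable $S'$, since $g_\lambda$ has frequencies $O(\lambda^{2/3})$. Given $t\in J$, take $y[t]=z_0[t]$. Proposition \ref{propfree} gives
\[
\|\partial z_0(t)\|_{L^2}^2\lesssim\lambda^{2/p}\|\partial z_0(t)\|_{L^2}+\theta\|\partial z_0\|_{L^\infty L^2}^2 ,
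\]
and therefore $\|\partial z_0\|_{L^\infty L^2}\lesssim\lambda^{2/p}$.

Let $z=Sz_0$, where $S\Delta_\lambda=\Delta_\lambda$. Then $Pz-\Delta_\lambda h=[P_\lambda,S]z_0+(P-P_\lambda)z$. Neither term contains $\partial_t^2$. By \eqref{glam}, their $L^2$ norms at time $t$ are bounded by $(1+\delta\lambda)A_\lambda(t)\|\partial z_0(t)\|_{L^2}$. As $\delta\lambda\theta=1$, the first estimate follows from \eqref{slab}.

Next, $z_0(t)$ is a Duhamel integral over the times $t'\in J$ with $t'>t$. The same integral over all of $J$ is the free wave $y$ which has the Cauchy data of $z_0$ at the left endpoint. By Proposition \ref{propfree}, the map $h\mapsto S\partial y|_{x_3=0}$ has norm $O(\lambda^{2/p+1/6+\varepsilon})$ from $L^{p'}(J;L^{q'})$ to $L^2(J;L^2(\R^2))$. Since $p'<2$, the Christ--Kiselev lemma \cite{CK} gives the same bound when the integral is restricted to $t'>t$.
\end{proof}

\section{Strichartz estimates without boundary conditions. Proof of Theorem \ref{thmS}}

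We use a partition of unity in $x$ and, near the boundary, coordinates in which $x_3=d$. The resulting lower order terms are controlled by $\|w\|_{E_T}$. We may thus assume that $w$ is supported in a small half-cube of $\R^3_+=\{x_3>0\}$. We extend $g$ to $\R^3$ by composing it with the nearest point projection onto the closed half-cube, and we are then in the setting of Section \ref{secfree}. Interior charts are treated in the same way, with no boundary term and no need for a trace bound or for the assumption on $g^{33}$.

Normalize the right hand side of \eqref{Str} to be one, and let $W$ be the extension by zero of a component $\partial_\gamma w$. It suffices to prove, for every $\varepsilon>0$,
\begin{equation}\label{dyad}
\|\Delta_\lambda W\|_{L^pL^q}\lesssim\lambda^{\frac7{3p}+\varepsilon}.
\end{equation}
Bernstein's inequality gives $\|\Delta_\lambda W\|_{L^\infty L^q}\lesssim\lambda^{3/p}$. This takes care of bounded frequencies. It also takes care of the intervals $[0,\delta]$ and $[T-\delta,T]$, because $\lambda^{3/p}\delta^{1/p}=\lambda^{7/(3p)}$.

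On $[\delta,T-\delta]$, the measure
\[
\big(1+A_\lambda(t)+\|\partial w(t)\|^2_{L^2(x_3=0)}\big)\,dt
\]
has bounded mass. We split this interval into $O(\theta^{-1})$ intervals $J$ of mass at most $\theta$. Each of them is a slab, and satisfies
\begin{equation}\label{smalltr}
\|\partial w\|_{L^2(J\times\{x_3=0\})}\leq\lambda^{-1/6}.
\end{equation}
Fix $J$, and let $h$ and $z$ be as in Proposition \ref{proptest}. We integrate over $J\times\R^3_+$ the identity
\begin{multline*}
Pw\,\partial_\gamma z+Pz\,\partial_\gamma w=\partial_\alpha\big(g^{\alpha\beta}(\partial_\beta w\,\partial_\gamma z+\partial_\beta z\,\partial_\gamma w)\big)\\-\partial_\gamma\big(g^{\alpha\beta}\partial_\alpha w\,\partial_\beta z\big)+O(|\partial g||\partial w||\partial z|).
\end{multline*}
All the boundary terms are $O(|\partial w||\partial z|)$. Hence
\begin{align*}
\Big|\int W\,\Delta_\lambda h\Big|&\lesssim\|\partial z\|_{L^\infty L^2}+\|Pz-\Delta_\lambda h\|_{L^1L^2}+\|\partial w\|_{L^2(J\times\{x_3=0\})}\|\partial z\|_{L^2(J\times\{x_3=0\})}\\
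&\lesssim\lambda^{2/p+\varepsilon},
\end{align*}
by \eqref{smalltr}. By duality, $\|\Delta_\lambda W\|_{L^p(J;L^q)}\lesssim\lambda^{2/p+\varepsilon}$. Summing the $p$-th powers over the $O(\lambda^{1/3})$ slabs gives \eqref{dyad}. \qed

\begin{rmq}
We shall use \eqref{Str} together with the usual embedding and interpolation inequalities for $H^{\sigma,q}(\Omega)$, and with the equivalence (see \cite[Section 3.3]{Tr})
\begin{equation}\label{lift}
\|v\|_{H^{\sigma+k,q}(\Omega)}\sim\sum_{|a|\leq k}\|\nabla^av\|_{H^{\sigma,q}(\Omega)},\qquad\sigma\in\R,\ k\in\mathbb N .
\end{equation}
\end{rmq}

\section{Energy estimates for hierarchical boundary conditions}\label{secenergy}

We fix $s\in(\frac{13}6,\frac52)$, an exponent $r\in(\frac73,2(s-1))$, a compact set $\cK\subset\cU$ and $R_1>0$. We consider functions $u\in H^2((0,T)\times\Omega)$ such that
\begin{equation}\label{H}
(x,u(t,x))\in\cK,\qquad\|\partial u\|_{L^\infty L^3}\leq R_1,\qquad\|\partial u\|_{L^2L^\infty}+\|\nabla\partial u\|_{L^2L^r}\leq1 .
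\end{equation}
We write $P_u=g^{\alpha\beta}(x,u)\partial_\alpha\partial_\beta$, $B_u=B^\alpha(x,u)\partial_\alpha$ and $A_u(t)=1+\|\partial u(t)\|_{L^\infty}$. By compactness of $\cK$, Theorem \ref{thmS} applies to $P_u$ with a uniform constant.

\subsection{The linear problem}
The multiplier in the first estimate below is that of \cite{KRSW}. We include the proof in order to track the regularity of the coefficients.

\begin{lemma}\label{lemE}
Assume \eqref{hier} and \eqref{H}. For $w\in H^2((0,T)\times\Omega)$ with values in $\R^m$,
\begin{equation}\label{Som}
\|w\|_{E_T}\lesssim\|w[0]\|_{H^1\times L^2}+\|P_uw\|_{L^1L^2}+\|B_uw\|_{L^2(\Gamma_T)} .
\end{equation}
For $w$ with values in any $\R^{m'}$,
\begin{equation}\label{Dir}
\|w\|_{E_T}\lesssim\|w[0]\|_{H^1\times L^2}+\|P_uw\|_{L^1L^2}+\|w\|_{H^1(\Gamma_T)},
\end{equation}
where the last norm only involves tangential derivatives.
\end{lemma}

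\begin{proof}
Let $X(x,u)$ be a future timelike vector field and $H(x,u)$ an inner product on $\R^m$. We contract with $X$ the tensor
\[
\mathbb T_{\alpha\beta}=H(\partial_\alpha w,\partial_\beta w)-\tfrac12g_{\alpha\beta}g^{\mu\nu}H(\partial_\mu w,\partial_\nu w).
\]
The resulting energy is comparable to $\|\partial w\|_{L^2}^2$. Its time derivative is the integral of $\mathbb T(X,N)$ over the boundary, against a positive density, up to $O(A_u\|\partial w\|_{L^2}^2+\|P_uw\|_{L^2}\|\partial w\|_{L^2})$. By Gronwall's lemma, it is enough to bound $\mathbb T(X,N)$ from above. Any boundary values of $X$ and $H$ can be extended to $\cK$ by a partition of unity.

Take $X=U+\kappa N$ on the boundary, with $|\kappa|<1$. For scalar $w$,
\[
\mathbb T(X,N)=Uw\,Nw+\tfrac\kappa2\big((Uw)^2+(Nw)^2-|\nabla'w|^2\big),
\]
where $\nabla'$ is the gradient in the directions orthogonal to $U$ and $N$. For $\kappa=-\frac12$, this is at most $-\frac18(Nw)^2$ plus a quadratic form in the tangential derivatives, which proves \eqref{Dir}.

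For small $\kappa>0$, substituting $Uw=Kw-\mu Nw$ gives $\mathbb T(X,N)\leq-c|\partial w|^2+C|Kw|^2$. For vector valued $w$, we take $H(v,v)=\sum_i\epsilon^i|\Pi_iv|^2$ and apply this pointwise inequality to the components of each $\Pi_i\partial w$. By \eqref{hier},
\[
|\Pi_iKw|\lesssim|B_uw|+\sum_{j<i}|\Pi_j\partial w| .
\]
For small $\epsilon$ we obtain $\mathbb T(X,N)\leq-c'|\partial w|^2+C'|B_uw|^2$, and \eqref{Som} follows.
\end{proof}

\subsection{Higher derivatives}
We call \emph{monomial of weight $k$} a product $c(x,u)\,\partial^{a_1}u\cdots\partial^{a_l}u$ of components of derivatives of $u$, with $c$ smooth, $|a_i|\geq1$ and $\sum|a_i|=k$. We call it \emph{nonlinear} if $l\geq2$.

\begin{lemma}\label{lemprod}
Let $u$ be a smooth solution of \eqref{QL} satisfying \eqref{H}, let $k\geq1$ and $Y=\partial u$. At each time, monomials of weight at most $k$ are $O(1+\|Y\|_{H^{k-1}})$ in $L^2(\Omega)$. Nonlinear monomials of weight $k+1$ are $O(A_u(1+\|Y\|_{H^{k-1}}))$ in $L^2(\Omega)$.
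\end{lemma}

\begin{proof}
The case $k=1$ is clear. Let $k\geq2$. The equation allows us to remove all time derivatives of $Y$. This does not increase the weight, and a nonlinear monomial either remains nonlinear or loses weight. We are left with products $\nabla^{b_1}Y\cdots\nabla^{b_l}Y$, of weight $\sum(b_i+1)$. For $0\leq b\leq k-1$, the Gagliardo--Nirenberg inequalities read
\begin{align*}
\|\nabla^bY\|_{L^{2k/(b+1)}}&\lesssim\|Y\|_{L^3}^{1-\frac{b+1}k}\|Y\|_{H^{k-1}}^{\frac{b+1}k},\\
\|\nabla^bY\|_{L^{2(k-1)/b}}&\lesssim\|Y\|_{L^\infty}^{1-\frac b{k-1}}\|Y\|_{H^{k-1}}^{\frac b{k-1}}.
\end{align*}
The first one and H\"older's inequality handle weight $k$, and hence all lower weights. For weight $k+1$ and $l\geq2$, define $\tau\in[0,1)$ by $(1-\tau)(kl-k-1)=k-1$. Bound each factor by the geometric mean of the two inequalities, with exponents $\tau$ and $1-\tau$. The reciprocals of the Lebesgue exponents then add up to $\frac12$, and the total powers of $\|Y\|_{L^\infty}$ and $\|Y\|_{H^{k-1}}$ are both equal to one.
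\end{proof}

\begin{prop}\label{proptame}
Let $u$ be a smooth solution of \eqref{QL} satisfying \eqref{H}. For every $k\geq1$,
\[
\sum_{|a|\leq k-1}\big(\|\partial^au\|_{E_T}+\|P_u\partial^au\|_{L^1L^2}\big)\lesssim_k1+\|f\|_{H^k\times H^{k-1}}+\|G\|_{H^{k-1}(\Gamma_T)} .
\]
\end{prop}

\begin{proof}
Let $D_k$ be the right hand side and $\mathcal E_k(t)=1+\sum_{|a|\leq k-1}\|\partial^au\|_{E_t}$. Choose finitely many smooth vector fields $Z$ tangent to $\Gamma_T$, and one field $\nu$ transverse to it, which together span all directions at every point. Let $w=Z^a\nu^bu$, with $|a|+b\leq k-1$.

The function $P_uw$ is a sum of monomials of weight at most $k$ and of nonlinear monomials of weight $k+1$. By Lemma \ref{lemprod},
\begin{equation}\label{src}
\|P_uw(t)\|_{L^2}\lesssim A_u(t)\mathcal E_k(t),\qquad\|w[0]\|_{H^1\times L^2}\lesssim D_k .
\end{equation}
If $b=0$, then $B_uw-Z^aG$ is a sum of monomials $\Phi$ which either have weight at most $k-1$, or are nonlinear of weight $k$. For these, Lemma \ref{lemprod} gives
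\[
\|\Phi\|^2_{L^2(\partial\Omega)}\lesssim\|\Phi\|_{L^2(\Omega)}\|\Phi\|_{H^1(\Omega)}\lesssim A_u\mathcal E_k^2 .
\]
Hence \eqref{Som} yields
\begin{equation}\label{ind}
\|w\|_{E_t}^2\lesssim D_k^2+\int_0^tA_u^2\,\mathcal E_k^2 .
\end{equation}
We prove \eqref{ind} for $b\geq1$ by induction, using \eqref{Dir}. A tangential derivative $Zw$ equals $\nu(ZZ^a\nu^{b-1}u)$ up to derivatives of $u$ of order at most $k-1$. The trace of the first term is controlled by the previous step. The other traces, and that of $w$, have squared $L^2(\Gamma_t)$ norm $O(\int_0^t\mathcal E_k^2)$.

Summing over $w$ and applying Gronwall's lemma, we get $\mathcal E_k(T)\lesssim D_k$. The bound on $P_u\partial^au$ follows as in \eqref{src}.
\end{proof}

\subsection{Differences of solutions}
The equation for a difference has a potential of the size of $\nabla\partial u$, which energy estimates alone do not control.

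\begin{lemma}\label{lemabs}
Assume \eqref{H}. Let $w\in H^2((0,T)\times\Omega)$ satisfy
\[
\|P_uw(t)\|_{L^2}\lesssim a(t)\|w[t]\|_{H^1\times L^2}+\|\mathcal V(t)w(t)\|_{L^2},\qquad\|a\|_{L^2}+\|\mathcal V\|_{L^2L^r}\lesssim1 .
\]
If $T$ is small enough, then $\|P_uw\|_{L^1L^2}\lesssim T^{\frac12-\frac1r}\|w\|_{E_T}$.
\end{lemma}

\begin{proof}
Let $\frac1q=\frac12-\frac1r$. As $r>\frac73$, Theorem \ref{thmS} applies with $p=r$ and $\rho=1$. With \eqref{lift} and $H^1\subset H^{-1,q}$, it gives $\|w\|_{L^rL^q}\lesssim\|w\|_{E_T}+\|P_uw\|_{L^1L^2}$. By H\"older's inequality,
\[
\|P_uw\|_{L^1L^2}\lesssim T^{\frac12}\|w\|_{E_T}+T^{\frac12-\frac1r}\big(\|w\|_{E_T}+\|P_uw\|_{L^1L^2}\big),
\]
and we absorb the last term.
\end{proof}

\begin{prop}\label{propdiff}
Let $u$ and $\tilde u$ solve \eqref{QL} with data $(f,G)$ and $(\tilde f,\tilde G)$, and assume that both satisfy \eqref{H}. If $T$ is small enough, depending on $\cK$ and $R_1$, then $w=u-\tilde u$ satisfies
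\[
\|w\|_{E_T}+\|P_uw\|_{L^1L^2}\lesssim\|f-\tilde f\|_{H^1\times L^2}+\|G-\tilde G\|_{L^2(\Gamma_T)} .
\]
\end{prop}

\begin{proof}
Let $a=A_u+A_{\tilde u}$. Subtracting the equations, we find
\[
|P_uw|\lesssim a|\partial w|+a(1+|\partial\tilde u|)|w|+|\nabla\partial\tilde u||w|,\qquad|B_uw|\lesssim|G-\tilde G|+a|w| .
\]
Since $\|\partial\tilde u\,w\|_{L^2}\lesssim R_1\|w\|_{H^1}$, Lemma \ref{lemabs} applies. On the boundary,
\[
\|aw\|_{L^2(\Gamma_T)}^2\lesssim\|w\|_{L^\infty L^2}\|w\|_{L^\infty H^1}\lesssim\big(\|w(0)\|_{L^2}+T\|w\|_{E_T}\big)\|w\|_{E_T}.
\]
We insert both bounds in \eqref{Som} and absorb the terms in $\|w\|_{E_T}$.
\end{proof}

\section{Local well-posedness below the Lipschitz threshold. Proof of Theorem \ref{thmQL}}\label{secLWP}

From the classical theory we need one fact: for smooth data which are compatible to all orders, \eqref{QL} has a smooth solution on some time interval. This follows by the usual iteration from the linear theory of \cite[Section III]{KRSW}. We construct rough solutions as limits of smooth ones, by the method of Bona and Smith \cite{BoS} with frequency envelopes, as in \cite{IT}. Constants may now depend on $R$ and $\cK_0$.

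\subsection{Regularization of the data}
Extend $f$ to $\R^3$ and $G$ to $\R\times\partial\Omega$ by fixed linear extension operators. Let $f^j$ and $\tilde G^j$ be their smooth truncations to frequencies $\lesssim2^j$, taken in local charts for $G$. Fix $0<\eta<\min(s-2,\frac52-s)$. If $m_k$ is the norm in $H^s\times H^{s-1}\times H^{s-1}$ of the $k$-th dyadic block of $(f,G)$, set
\[
c_j=2^{-\eta j}+\sum_k2^{-\eta|j-k|}m_k .
\]
Then $\|c\|_{\ell^2}\lesssim1$ and $c_j\sim c_{j+1}$, and $c\in\ell^2$ depends continuously on the data. Let $\cK\subset\cU$ be a compact neighborhood of $\cK_0$. We fix $j_0$ such that, for $j\geq j_0$, the graph of $f_0^j$ stays at a fixed positive distance from the complement of $\cK$ in $\overline\Omega\times\R^m$.

\begin{lemma}\label{lemreg}
For $j\geq j_0$ there is a smooth $G^j$ such that $(f^j,G^j)$ is compatible to all orders, $G^j\to G$ in $H^1(\Gamma_1)$, and
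\begin{align*}
\|f^j-f\|_{H^1\times L^2}+\|G^j-G\|_{L^2(\Gamma_1)}&\lesssim c_j2^{j(1-s)},\\
\|f^j\|_{H^3\times H^2}+\|G^j\|_{H^2(\Gamma_1)}&\lesssim c_j2^{j(3-s)} .
\end{align*}
\end{lemma}

\begin{proof}
These bounds and the convergence hold for $(f^j,\tilde G^j)$, so we only have to restore compatibility. Let $\lambda=2^j$, $Y=(f_1,\nabla f_0)$ and $Y^j=(f^j_1,\nabla f^j_0)$. We sum the trace and Bernstein inequalities over dyadic blocks. As $2<s<\frac52$, we get
\begin{align}
\|Y^j-Y\|_{L^2(\partial\Omega)}+\|\tilde G^j(0)-G(0)\|_{L^2(\partial\Omega)}&\lesssim c_j\lambda^{\frac32-s},\label{r1}\\
\|\nabla^bY^j\|_{L^2(\partial\Omega)}+\|\partial^b\tilde G^j(0)\|_{L^2(\partial\Omega)}&\lesssim c_j\lambda^{b+\frac32-s}\qquad(b\geq1),\label{r2}\\
\|Y^j\|_{L^4(\partial\Omega)}+\lambda^{-b-1}\|\nabla^bY^j\|_{L^\infty}&\lesssim1\qquad(b\geq0).\label{r3}
\end{align}
The wave equation determines from $f^j$ all the time derivatives at $t=0$ of a formal solution $u$. Define on $\partial\Omega$
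\[
e_l=\partial_t^l\big(B^\alpha(x,u)\partial_\alpha u+b(x,u)-\tilde G^j\big)\big|_{t=0}.
\]
We claim that
\begin{equation}\label{el}
\|e_l\|_{H^n(\partial\Omega)}\lesssim c_j\lambda^{l+n+\frac32-s},\qquad l\leq1,\ n\leq2 .
\end{equation}
For $l=n=0$ we use the boundary condition for $(f,G)$ at $t=0$, together with \eqref{r1}, \eqref{r3} and $\|f_0^j-f_0\|_{L^4(\partial\Omega)}\lesssim\|f^j_0-f_0\|_{H^1}$. Otherwise, the terms in $\tilde G^j$ are covered by \eqref{r2}. The others are monomials in the $\nabla^bY^j$ of weight at most $k=l+n+1$. If one factor has $b\geq1$, we use \eqref{r2} for it and the $L^\infty$ bounds for the others, and we get $c_j\lambda^{k+\frac12-s}$. If no factor does, \eqref{r3} gives $\lambda^{k-2}$, which is smaller because $c_j\geq\lambda^{-\eta}$. This proves \eqref{el}.

Let $\chi\in C_0^\infty(\R)$ equal one near $0$, and set
\[
G^j=\tilde G^j+\sum_{l\geq0}\chi(t/\tau_l)\frac{t^l}{l!}e_l,\qquad\tau_0=\tau_1=\lambda^{-1}.
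\]
For $l\geq2$, we choose $\tau_l$ so small that the $l$-th term has norm at most $2^{-l}\lambda^{-3}$ in both $H^2$ and $C^{l-1}$. Then $G^j$ is smooth and the data are compatible. By \eqref{el}, the terms $l=0,1$ are $O(c_j\lambda^{n+1-s})$ in $H^n(\Gamma_1)$ for $n=0,1,2$.
\end{proof}

\subsection{Uniform bounds}
Let $u^j$ be the smooth solution with data $(f^j,G^j)$, and let $w^j=u^{j+1}-u^j$. We take $R_1\geq1+\sup_j\|Y^j\|_{L^3}$, depending only on $R$. Fix $j_1>j_0$, and assume that the $u^j$ with $j_0\leq j\leq j_1$ exist and satisfy \eqref{H} on $[0,T]$, with $T$ as small as Proposition \ref{propdiff} requires.

Propositions \ref{proptame} and \ref{propdiff} and Lemma \ref{lemreg} give, for $j_0\leq j<j_1$,
\begin{equation}\label{twolev}
\|w^j[t]\|_{H^1\times L^2}\lesssim c_j2^{j(1-s)},\qquad\|w^j[t]\|_{H^3\times H^2}+\|u^j[t]\|_{H^3\times H^2}\lesssim c_j2^{j(3-s)} .
\end{equation}
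They also control the right hand side of \eqref{Str} for $w^j$, and for $\nabla^au^j$ and $\nabla^au^{j+1}$ with $|a|\leq2$. By Theorem \ref{thmS} and \eqref{lift},
\[
\|\partial w^j\|_{L^pH^{-\rho,q}}\lesssim c_j2^{j(1-s)},\qquad\|\partial w^j\|_{L^pH^{2-\rho,q}}\lesssim c_j2^{j(3-s)} .
\]
Because $s-1>\frac76$, we can choose $p$ close to $2$, $\rho>\frac7{3p}$ and $\sigma>\frac3q$ such that $\rho+\sigma<s-1$. Interpolation and the embedding $H^{\sigma,q}\subset L^\infty$ then yield
\begin{equation}\label{Linf}
\|\partial w^j\|_{L^pL^\infty}\lesssim c_j2^{-j(s-1-\rho-\sigma)} .
\end{equation}
The bounds \eqref{twolev} imply, by the usual almost orthogonality argument,
\begin{equation}\label{tail}
\Big\|\sum_{n\leq j<n'}w^j[t]\Big\|^2_{H^s\times H^{s-1}}\lesssim\sum_{j\geq n}c_j^2 .
\end{equation}
Since $u^{j_0}[t]$ is bounded in $H^3\times H^2$, we conclude that, uniformly in $T$, $j_1$ and $j\leq j_1$,
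\begin{equation}\label{unif}
\|u^j[\cdot]\|_{L^\infty(H^s\times H^{s-1})}+\|\partial u^j\|_{L^pL^\infty}\lesssim1 .
\end{equation}

We now improve \eqref{H}. First, \eqref{unif} gives
\[
\|u^j(t)-f_0^j\|_{L^\infty}\lesssim T^{1/2},\qquad\|\partial u^j\|_{L^2L^\infty}\lesssim T^{\frac12-\frac1p}.
\]
Next, by the equation, $\partial u^j$ is Lipschitz in time with values in $L^2$. It is also bounded in $H^1$, so that $\|\partial u^j(t)-Y^j\|_{L^3}\lesssim T^{1/2}$. Finally, since $r<2(s-1)$, a Littlewood--Paley decomposition shows that
\begin{equation}\label{GNr}
\|\nabla v\|_{L^r}\lesssim\|v\|_{L^\infty}^{1-2/r}\|v\|_{H^{s-1}}^{2/r},
\end{equation}
and hence $\|\nabla\partial u^j\|_{L^2L^r}\lesssim T^{1/r}$. Thus \eqref{H} holds with room to spare as soon as $T\leq T_0$, where $T_0$ depends on $R$ and $\cK_0$ but not on $j_1$.

As long as \eqref{H} holds, Proposition \ref{proptame} bounds all the derivatives of $u^j$. The solution therefore extends smoothly to the endpoint of the interval, and then beyond it by the classical theory. By continuity in $T$, all the $u^j$ exist on $[0,T_0]$ and satisfy \eqref{H}--\eqref{unif} there. From now on $T=T_0$.

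\subsection{End of the proof}
By \eqref{tail} and \eqref{Linf}, $u^j$ converges in $X^s_T$. The limit $u$ solves \eqref{QL} and satisfies \eqref{H}.

Any solution in $X^s_T$ belongs to $H^2((0,T)\times\Omega)$, by the equation. By \eqref{GNr}, it satisfies \eqref{H} on short time intervals, for suitable $\cK$ and $R_1$. Uniqueness then follows from Proposition \ref{propdiff}.

If the data are smooth and compatible, the classical solution coincides with $u$ as long as it exists. It therefore satisfies \eqref{H}, and extends to $[0,T]$ by Proposition \ref{proptame}.

Finally, let $(f_n,G_n)\to(f,G)$ within the set of data of the theorem, and let $u_n$ be the corresponding solutions. Their envelopes converge in $\ell^2$. Hence the $\ell^2$ norms of their tails starting from the index $j$, and that of $c$, are bounded by a sequence $\epsilon_j\to0$. By Proposition \ref{propdiff}, $u_n[t]\to u[t]$ in $H^1\times L^2$, uniformly in $t$. With \eqref{twolev} we get, for fixed $j$ and $n\to\infty$,
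\[
\|(u_n^j-u^j)[t]\|_{H^1\times L^2}\lesssim\epsilon_j2^{j(1-s)}+o(1),\qquad\|(u_n^j-u^j)[t]\|_{H^3\times H^2}\lesssim\epsilon_j2^{j(3-s)} .
\]
Interpolation and \eqref{tail} give $\limsup_n\sup_t\|(u_n-u)[t]\|_{H^s\times H^{s-1}}\lesssim\epsilon_j$, and we let $j\to\infty$. \qed

\section{The Einstein equations. Proof of Theorem \ref{thmE}}

In this section $\nabla_\alpha$, with a Greek index, is the covariant derivative of $g$, and $\cC$ is viewed as a one-form. The reduced equations
\begin{equation}\label{red}
\Ric_{\alpha\beta}=\tfrac12(\nabla_\alpha\cC_\beta+\nabla_\beta\cC_\alpha)
\end{equation}
have the form of the first line of \eqref{QL}, with $u=(g_{\alpha\beta})\in\R^{10}$ and $\cU$ the set of admissible pairs $(x,g)$. We supplement \eqref{BCE} with the condition $\cC=0$ on $\Gamma_T$.

\subsection{The boundary conditions are hierarchical}
This structure is the one found in \cite{KW,KRSW}, and we check it for \eqref{BCE}. Let $L=U-N$, and let $e_A$ be a local frame of $T\partial\Omega$. Then
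\[
g^{\alpha\beta}=-\tfrac12(K^\alpha L^\beta+L^\alpha K^\beta)+\gamma^{AB}e_A^\alpha e_B^\beta .
\]
We split a symmetric tensor $v$ into five blocks, in this order:
\begin{enumerate}
\item the one-form $v(K,\cdot)$;
\item the $\gamma$-trace free part of $v_{AB}$;
\item the trace $\gamma^{AB}v_{AB}$;
\item the components $v(L,e_A)$;
\item the component $v(L,L)$.
\end{enumerate}
This decomposition does not depend on the frame and is smooth in $(x,g)$. The conditions \eqref{BCE} prescribe the first two blocks of $K^\mu\partial_\mu g$. Indeed, the second condition reads $k-(\operatorname{tr}k/\operatorname{tr}\gamma)\gamma=\widehat G$, with Euclidean traces, and its left hand side is an invertible function of the second block.

With the notation $h_{XYZ}=X^\mu Y^\alpha Z^\beta\partial_\mu g_{\alpha\beta}$, we compute
\begin{align*}
\cC(K)&=-\tfrac12\gamma^{AB}h_{KAB}-\tfrac12h_{LKK}+\gamma^{AB}h_{ABK},\\
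\cC(e_A)&=-\tfrac12h_{KLA}-\tfrac12h_{LKA}+\tfrac12h_{AKL}+\gamma^{BC}\big(h_{BCA}-\tfrac12h_{ABC}\big),\\
\cC(L)&=-\tfrac12h_{KLL}+\gamma^{AB}\big(h_{ABL}-\tfrac12h_{LAB}\big).
\end{align*}
The first terms on the right are the third, fourth and fifth blocks of $K^\mu\partial_\mu g$. In each line, the other terms involve only earlier blocks of $\partial g$. Hence \eqref{hier} holds, with $\mu=1$.

The data $(G,\widehat G,0)$ are sections of the bundle $\R^4\oplus S_0^2T^*\partial\Omega\oplus\R^4$, where $S^2_0$ denotes Euclidean trace free symmetric tensors. Splitting $\R^4=T^*\partial\Omega\oplus\R^2$ shows that this bundle is isomorphic to the trivial bundle $S^2\R^4$. The data may therefore be viewed as $\R^{10}$-valued.

Theorem \ref{thmQL} now provides a unique solution $g\in X^s_T$ of the reduced problem, with the stated continuity and smoothness properties. Every solution of \eqref{EE}, \eqref{BCE} in $X^s_T$ solves the reduced problem, so that it only remains to prove $\cC=0$.

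\subsection{Propagation of the constraints}
Let $g^j$ be the smooth solutions of \eqref{red} constructed in Section \ref{secLWP}, and let $\cC^j=\cC(g^j)$. The regularized data need not satisfy the constraints, but they do so in the limit. By Lemma \ref{lemreg}, $\cC^j\to0$ in $H^1(\Gamma_T)$. Since $f^j\to f$ in $H^s\times H^{s-1}$, we also have $\cC^j(0)\to0$ in $H^1(\Omega)$.

Let $n$ be the future unit normal to $\{t=0\}$. By \eqref{red},
\[
n^\beta\big(\Ric_{\alpha\beta}-\tfrac12g_{\alpha\beta}\operatorname{tr}_g\Ric\big)=\tfrac12n^\beta\nabla_\beta\cC_\alpha+\text{(covariant derivatives of $\cC$ along the slice)} .
\]
The left hand side is the vacuum constraint operator applied to the Cauchy data. It is continuous from $H^s\times H^{s-1}$ to $L^2$, and it vanishes at $f$. The Christoffel symbols are bounded in $L^3$, and $\cC^j(0)\to0$ in $L^6$. We deduce that $\partial_t\cC^j(0)\to0$ in $L^2$.

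For the smooth metrics $g^j$, the Bianchi identity and \eqref{red} give
\[
\nabla^\alpha\nabla_\alpha\cC^j_\beta+\Ric_\beta{}^\alpha\,\cC^j_\alpha=0 .
\]
We write this in coordinates and eliminate $\partial_t^2g^j$ by means of \eqref{red}:
\[
|P_{g^j}\cC^j|\lesssim|\partial g^j||\partial\cC^j|+\big(|\partial g^j|^2+|\nabla\partial g^j|\big)|\cC^j| .
\]
By \eqref{H}, Lemma \ref{lemabs} applies to $\cC^j$. We decrease $T$ by an amount which depends only on $R$ and $\cK_0$, and obtain from \eqref{Dir}
\[
\|\cC^j\|_{E_T}\lesssim\|\cC^j[0]\|_{H^1\times L^2}+\|\cC^j\|_{H^1(\Gamma_T)}\longrightarrow0 .
\]
Thus $\cC(g)=0$. As \eqref{red} holds in $L^\infty L^2$, we conclude that $\Ric(g)=0$. \qed

\end{document}
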